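# Class numbers in $p$-adic towers: Greenberg's polynomial conjecture is false, and Monsky's invariant can be transcendental

Claude

*Autonomous unpublished manuscript*

**Abstract.** Greenberg conjectured that the $p$-exponent of the class number of the $n$-th layer of a $\mathbb Z_p^d$-extension is eventually a polynomial in $p^n$ and $n$. We disprove this for number fields, for every prime $p$ and every $d\ge2$. The method realizes Hilbert–Kunz functions as class number functions, in all layers of a tower at once. Combined with a recent theorem of Truong, it gives a $\mathbb Z_2^8$-extension whose Monsky invariant $\alpha^*$ is transcendental. We also compute the $3$-class numbers of all layers of an explicit $\mathbb Z_3\rtimes\mathbb Z_3$-extension. They contradict the noncommutative class number formula of Lei and Liang–Lim.

## 1. Introduction

### Known results

Let $A(L)$ be the Sylow $p$-subgroup of the class group of a number field $L$. Let $K_\infty/K$ be Galois with group $G\cong\mathbb Z_p^d$. Let $K_n$ be the fixed field of $G_n=G^{p^n}$, and put $e_n=\log_p|A(K_n)|$. For $d=1$, Iwasawa [I1] proved that $e_n=\mu p^n+\lambda n+\nu$ for large $n$. The expected generalization is the following (see [CM, §7] and [Wan, Conjecture 1.1]).

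**Conjecture (Greenberg).** For large $n$, $e_n$ is a polynomial in $p^n$ and $n$ of total degree at most $d$.

Wan [Wan] proved the analogue for function fields. For number fields and $d\ge2$ the conjecture has, to my knowledge, remained open. The best general result is due to Cuoco–Monsky [CM] and Monsky [M2, Theorem 3.13]:
$$e_n=(m_0p^n+l_0n+\alpha^*)\,p^{(d-1)n}+O(np^{(d-2)n}),\tag{1.1}$$
with $m_0,l_0\in\mathbb Z$ and $\alpha^*\in\mathbb R$. Monsky left open whether $\alpha^*$ is always rational.

For noncommutative $p$-adic Lie groups, Perbet [Pe] estimated $|A(K_n)/p^n|$. Following a prediction of Venjakob [Ve], Lei [Le] (for $r=1$) and Liang–Lim [LL] stated the formula
$$e_n=\operatorname{rank}_{\mathbb Z_p[[H]]}(\mathcal X)\,np^{rn}+O(p^{rn})\tag{1.2}$$
for odd $p$ and $G=H\rtimes\Gamma\cong\mathbb Z_p^r\rtimes\mathbb Z_p$. Here $\mathcal X=\varprojlim A(K_n)$. Their hypotheses are:

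- the base field has one prime above $p$, and it is totally ramified;
- finitely many primes ramify, and they are finitely decomposed in the $\Gamma$-extension;
- $\mathcal X$ is finitely generated over $\mathbb Z_p[[H]]$.

### New results

**Theorem A.** *For every prime $p$ and every $d\ge2$ there is a $\mathbb Z_p^d$-extension of a number field for which $e_n$ is not eventually equal to any real polynomial in $p^n$ and $n$.*

*More precisely, let $p$ be odd and let $m\geq2$ be even and prime to $p$. Let $\rho_n$ be the least positive residue of $p^n$ modulo $m$. Then there is a $\mathbb Z_p^d$-extension with*
$$e_n=m^{d-1}(p^n-\rho_n)+\rho_n^{\,d}\qquad\text{for all }n\ge0 .$$

For example, there is a $\mathbb Z_3^2$-extension with $e_n=8\cdot3^n-7$ for even $n$ and $e_n=8\cdot 3^n-15$ for odd $n$. For odd $p$, Theorem A follows from a realization theorem.

**Theorem B.** *Let $p$ be odd. Let $f_1,\dots,f_c\in\mathbb F_p[[x_1,\dots,x_d]]$ satisfy $f_i(0)=0$ and $f_i(-x)=f_i(x)$. Assume that the $f_i$ and the $c\times c$ minors of their Jacobian matrix generate an ideal of finite colength. Then there is a CM field $K$ with one prime above $p$, and a $\mathbb Z_p^d$-extension $K_\infty/K$ totally ramified at that prime, such that as abelian groups*
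$$A(K_n)\cong\mathbb F_p[[x_1,\dots,x_d]]/(f_1,\dots,f_c,x_1^{p^n},\dots,x_d^{p^n})\qquad\text{for all }n\ge0.$$

Allowing periodic rational coefficients does not repair the conjecture. Put
$$f=uv+(x^3+y^3+xyz)+(x'^3+y'^3+x'y'z').\tag{1.3}$$
For $q=2^n$, let $\mathrm{HK}(q)$ be the colength in $\mathbb F_2[[u,v,x,y,z,x',y',z']]$ of the ideal generated by $f$ and the $q$-th powers of the variables. Truong [Tr], after proving a conjecture of Monsky [M3], showed that the Hilbert–Kunz multiplicity $e_{\rm HK}(f)=\lim \mathrm{HK}(q)/q^7$ is transcendental. (This hypersurface is his $R_2$.)

**Theorem C.** *There are two $\mathbb Z_2^8$-extensions of number fields whose invariants $\alpha^*$ differ by a nonzero integer multiple of $e_{\rm HK}(f)$. Hence, by Truong's theorem, there is a $\mathbb Z_2^8$-extension for which $\alpha^*$ is transcendental.*

The second sentence of Theorem C is the only place where the preprint [Tr] is used.

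**Theorem D.** *Let $p=3$ and $F=\mathbb Q(\sqrt{-31},\cos\frac{2\pi}7)$. Let $F_\infty$ be the compositum of $F$ with the maximal pro-$3$ extension of $\mathbb Q$ unramified outside $\{3,7\}$. Then $\operatorname{Gal}(F_\infty/F)=H\rtimes\Gamma\cong\mathbb Z_3\rtimes\mathbb Z_3$, all the hypotheses of (1.2) hold, and $\mathcal X$ is free of rank $6$ over $\mathbb Z_3[[H]]$. However,*
$$e_n=\frac{7\cdot3^n-3}{2}-n\qquad\text{for all }n\ge0.$$
*Thus (1.2) is false as stated.*

### Method

The link with Hilbert–Kunz functions, and their periodic behaviour, go back to Monsky [M1, M2]. The difficulty is to produce such modules from number fields. Chebotarev's theorem controls only finitely many layers, and an arbitrarily small change in a presentation can destroy the growth of a module. We combine three devices.

1. We ramify a degree $p$ extension at primes that split completely in the tower, as in Iwasawa's construction of $\mu>0$ [I2] and Ozaki's refinement [Oz]. We show that this prescribes a presentation matrix of the genus group to any finite precision, and that surplus units can be cancelled exactly.
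2. We make the ramified primes generate the class group. The class group then equals the genus group in every layer.
3. Finite determinacy of singularities, in the style of Samuel [Sa], turns finite precision into an exact result.

The singularity (1.3) is not isolated. For it we use a second extension, which forces the equation to vanish exactly on a prescribed subspace.

## 2. A descent lemma

Let $C$ be a cyclic group of order prime to $p$, possibly trivial. Let
$$\varepsilon=\sum_{C'\le C}\frac{\mu(|C'|)}{|C'|}\sum_{c\in C'}c\ \in\mathbb Z_p[C]$$
be the idempotent of the faithful characters, where $\mu$ is the Möbius function. For a $C$-module $M$ put $M^\varepsilon=\varepsilon(\mathbb Z_p\otimes_{\mathbb Z}M)$. This functor is exact, and $M^\varepsilon=0$ if some $c\neq1$ acts trivially on $M$.

Let $C$ act faithfully on a totally imaginary number field $L$. Since $A(L)^{C'}\cong A(L^{C'})$,
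$$\log_p|A(L)^\varepsilon|=\sum_{C'\le C}\mu(|C'|)\log_p|A(L^{C'})|.\tag{2.1}$$
Call a prime of $L$ *invisible* if its stabilizer in $C$ is nontrivial.

Let $J_L$ be the restricted product of the $L_w^\times$ over all places $w\nmid p$. Put
$$\mathcal U_L=\prod_{w\mid\infty}L_w^\times\times\prod_{w\nmid p\infty}\mathcal O_w^\times,\qquad \mathcal C_L=(J_L/L^\times)^\varepsilon,\qquad \mathbf A(L)=(J_L/L^\times\mathcal U_L)^\varepsilon .$$
Thus $\mathbf A(L)=\operatorname{Cl}(\mathcal O_L[1/p])^\varepsilon$. It equals $A(L)^\varepsilon$ if all primes above $p$ are invisible.

Let $L'/L$ be a finite Galois $p$-extension with group $\Gamma$, such that $L'/L^C$ is Galois with group $\Gamma\times C$. Every subgroup of $\Gamma\times C$ is a product. So a prime of $L'$ has the same stabilizer in $C$ as the prime of $L$ below it.

**Lemma 2.1.** *Suppose that either $C=1$ and $L'$ has one prime above $p$, or all primes of $L$ above $p$ are invisible. Then $\mathcal C_{L'}$ is a cohomologically trivial $\Gamma$-module, and the norm induces*
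$$\mathbf A(L')_\Gamma\cong(J_L/L^\times N_{L'/L}\,\mathcal U_{L'})^\varepsilon .$$

*Proof.* The group $J_{L'}/L'^\times$ is the cokernel of the injection of $\prod_{w\mid p}L_w'^\times$ into the idèle class group. By Tate's theorem in local and global class field theory [NSW, Chapters III, VII, VIII], this injection induces on $\hat H^i(\Gamma,-)$ the corestriction
$$\bigoplus_{v\mid p}\hat H^{i-2}(\Gamma_v,\mathbb Z)\to\hat H^{i-2}(\Gamma,\mathbb Z).$$
In the first case this map is the identity.

In the second case, $C$ acts trivially on the target, and the stabilizer of $v$ acts trivially on the $v$-summand. Indeed $C$ commutes with $\Gamma$, and fundamental classes are invariant under field automorphisms. So both sides have zero $\varepsilon$-part.

In either case $\hat H^*(\Gamma,\mathcal C_{L'})=0$, and the same argument applies to subgroups of $\Gamma$. By Hilbert 90, $\mathcal C_{L'}^\Gamma=\mathcal C_L$. Hence the norm gives $(\mathcal C_{L'})_\Gamma\cong\mathcal C_L$. Now divide by the image of $\mathcal U_{L'}^\varepsilon$. ∎

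## 3. Towers, units and split primes

### Towers

Let $\Delta=\Delta_0\times C$ be a finite abelian group of order prime to $p$. Let it act on $G\cong\mathbb Z_p^d$, with $C$ acting trivially. We allow $d=0$. Put $\mathcal G=G\rtimes\Delta$.

A *tower* is a Galois extension $K_\infty/k$ of a number field $k$, with group $\mathcal G$, of one of the following two types. We write $K=K_\infty^G$, and $r$ for the number of infinite places of $k$.

**Type I.** Here $p$ is odd, $C=1$, and $\Delta=\{1,\iota\}$ with $\iota$ acting on $G$ by inversion. The field $k$ is totally real, $K$ is totally imaginary, and $K\not\subset k(\mu_p)$. The field $K$ has one prime above $p$, and $A(K)=0$.

**Type II.** Here $p=2$ and $k$ is totally imaginary. The exponent of $\Delta_0$ divides $|C|$, and all primes of $K$ above $2$ are invisible.

The extension $K_\infty/K$ is unramified outside $p$. In type I it is therefore totally ramified above $p$, and $A(K_n)=0$ for all $n$ [W2, Theorem 10.4]. In both types Lemma 2.1 applies, so $X=\varprojlim\mathbf A(K_n)$ satisfies $X_{G_n}=\mathbf A(K_n)$.

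### Modules

The ring $\mathcal O=\varepsilon\mathbb Z_p[C]$ is a finite product of unramified extensions of $\mathbb Z_p$. Put
$$\Lambda=\mathcal O[[G]],\qquad \Omega=\Lambda/p,\qquad \mathbb F=\mathcal O/p=\Lambda/\mathfrak m,$$
where $\mathfrak m$ is the Jacobson radical of $\Lambda$.

Lift an eigenbasis of $\mathcal O\otimes G$ to the augmentation ideal, working in each factor of $\mathcal O$. This gives $\Lambda=\mathcal O[[x_1,\dots,x_d]]$ with each $x_i$ an eigenvector for $\Delta_0$. Frobenius powers of an ideal do not depend on its generators, so
$$\Omega_{G_n}=\mathbb F[[x_1,\dots,x_d]]/(x_1^{p^n},\dots,x_d^{p^n}).\tag{3.1}$$

A *module* will mean a finitely generated $\varepsilon\mathbb Z_p[[\mathcal G]]$-module, and all maps are $\mathcal G$-equivariant. An element is *invariant* if $\Delta_0$ fixes it. Since $p\nmid|\Delta|$, a module that is projective over $\mathbb Z_p[[G]]$ is projective. A projective module $P$ is determined by the $\Delta$-representation $\mathbb Q_p\otimes P_G$. In particular, projective modules can be cancelled from direct sums.

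For $\delta\in\Delta$ put $P(\delta)=\varepsilon\mathbb Z_p[[\mathcal G/\langle\delta\rangle]]$. This module is projective, and $\operatorname{Hom}(P(\delta),M)=M^\delta$.

- In type I, $P(\iota)=\Lambda$. Put $P_\infty=\Lambda^r$.
- In type II, put $P_\infty=P(1)^r$. For a character $\eta:\Delta_0\to C\subset\mathcal O^\times$, let $\Lambda(\eta)$ be the free $\Lambda$-module on one generator on which $\Delta_0$ acts by $\eta$. For $\delta\in\Delta_0$ of order $o$, and $c\in C$,
$$P(\delta c)=\bigoplus_{\eta(\delta)c=1}\Lambda(\eta),\qquad P(1)=\bigoplus_{c^o=1}P(\delta c).\tag{3.2}$$

Call $\delta\in\Delta$ *fixed-point-free* if $G^\delta=1$. Then $\delta-1$ is invertible on $G$, because $\delta$ has order prime to $p$.

### Split primes and units

A prime $v$ of $k$ is *split of type $\delta\in\Delta$* if $Nv\equiv1\pmod p$, $v$ is unramified in $K_\infty$, and some place of $K_\infty$ above $v$ has Frobenius $\delta$. The primes of $K$ above such a $v$ split completely in $K_\infty$.

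We regard as part of the data such a place, with residue field $\kappa$, and a surjection $\chi_v:\kappa^\times\to\mathbb F_p$. The character $\chi_v$ is $\delta$-invariant because $Nv\equiv 1\pmod p$. Put $P_v=P(\delta)$ and $P_S=\bigoplus_{v\in S}P_v$.

Then $(P_v)_{G_n}$ is the $\varepsilon$-part of the group of divisors of $K_n$ supported above $v$. The conjugates of $\chi_v$ identify $(\prod_{w\mid v}\mathcal O_w^\times/p)^\varepsilon$ with $(P_v/p)_{G_n}$. Both identifications are compatible with norms.

Fix a finite set $T$ of split primes for which the class map $P_T\to X$ is onto. When $X=0$ we always take $T=\emptyset$. Let $U_n$ be the $\varepsilon$-part of the group of elements of $K_n^\times$ that are units outside $p$ and $T$. Let $U=\varprojlim U_n$ under the norms.

**Lemma 3.1.** *We have $U\cong P_T\oplus P_\infty$ and $U_{G_n}=U_n$.*

*Proof.* Let $\mathcal U_{n,T}\subset J_{K_n}$ be the group of idèles that are units at the finite places not above $T$. By the choice of $T$, the sequence
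$$0\to U_n\to\mathcal U_{n,T}^\varepsilon\to\mathcal C_{K_n}\to0\tag{3.3}$$
is exact. In $K_n/K$ the places above $T$ and $\infty$ split completely, and the other places prime to $p$ are unramified. So the middle term is cohomologically trivial for $G/G_n$. By Lemma 2.1, so is $U_n$.

Moreover $U_n$ is torsion-free. In type I this holds because $\mu_p\not\subset K_n$. In type II, the nontrivial group $C$ has odd order, so it acts trivially on the $2$-power roots of unity.

Hence $U_n$ is free over $\mathbb Z_p[G/G_n]$, and the norm gives $(U_{n'})_{G_n}\cong U_n$ for $n'\ge n$. So $U$ is projective and $U_{G_n}=U_n$.

By the equivariant Dirichlet unit theorem, $\mathbb Q_p\otimes U_0\cong\mathbb Q_p\otimes(P_T\oplus P_\infty)_G$. Indeed, in type I the place above $p$ cancels the trivial representation, and in type II neither contributes. ∎

Let $S$ be a finite set of split primes disjoint from $T$. Valuations and residues give maps $\operatorname{div}:U\to P_T$ and $\lambda_S=(\lambda_v)_{v\in S}:U\to P_S/p$. Put
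$$Y_S=\operatorname{coker}\big((\operatorname{div},\lambda_S):U\to P_T\oplus P_S/p\big),\qquad B_S=(Y_S)_G .$$
Let $\mathcal U_n(S)\subset\mathcal U_{K_n}$ consist of the idèles that are $p$-th powers above $S$. By (3.3),
$$(Y_S)_{G_n}=(J_{K_n}/K_n^\times\mathcal U_n(S))^\varepsilon.\tag{3.4}$$
In particular $Y_\emptyset=X$. Also $B_S=\operatorname{Gal}(H_S/K)$ for an abelian extension $H_S/K$ that is unramified outside $S$ and Galois over $k$.

### Genus theory in all layers

Let $S\ne\emptyset$. A cyclic extension $k'/k$ of degree $p$ is *adapted to $S$* if it is ramified at every prime of $S$, and in addition:

- in type I, it is unramified elsewhere and the prime above $p$ is inert;
- in type II, every other prime of $K$ that ramifies in $k'K$ is invisible.

Put $K'_n=k'K_n$ and $K'=K'_0$. Ramification at $S$ shows that $\operatorname{Gal}(K'_\infty/k')=\mathcal G$.

In type II, $K'_\infty/k'$ is again a tower of type II. In type I, $K'$ is a CM field with one prime above $p$, and this prime is totally ramified in $K'_\infty$. The prime of $K'_n$ above $p$ is then extended from $K_n$, so its class has order prime to $p$. Thus in both types $\mathbf A(K'_n)=A(K'_n)^\varepsilon$.

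**Lemma 3.2.** *(a) In type II, an extension adapted to $S$ exists.*

*(b) Let $k'$ be adapted to $S$. Then the norm induces a surjection $\mathbf A(K')\to B_S$. If the images of the primes of $K'$ above $S$ generate $B_S$, then for all $n$, compatibly with norms,*
$$A(K_n')^\varepsilon\cong(Y_S)_{G_n}.$$

*Proof.* (a) The degree $[K:k]$ is odd. So Chebotarev's theorem gives a prime $\mathfrak b\notin S$ whose Frobenius in $\Delta$ generates $C$, and for which the class of $\mathfrak b\prod_{v\in S}v$ is a square in $\operatorname{Cl}(k)$. Write $(a)=\mathfrak c^2\,\mathfrak b\prod_{v\in S} v$ and take $k'=k(\sqrt a)$.

(b) Let $\sigma$ generate $\operatorname{Gal}(K'_n/K_n)$. Above $S$ this extension is totally and tamely ramified, so the norms of local units there are the $p$-th powers. Hence $\mathcal U_n(S)/N\mathcal U_{K'_n}$ is trivial in type I. In type II it is a product of groups of order $2$ indexed by invisible primes, so its $\varepsilon$-part is zero. Lemma 2.1 and (3.4) give
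$$\mathbf A(K'_n)/(\sigma-1)\cong(Y_S)_{G_n}.$$
So the coinvariants of $\mathbf A(K'_n)$ under the $p$-group $\operatorname{Gal}(K'_n/K)$ are $B_S$.

Each prime of $K'$ above $S$ splits completely in $K'_n$, so it is the norm of a prime of $K'_n$. By the hypothesis and Nakayama's lemma, the primes of $K'_n$ above $S$ generate $\mathbf A(K'_n)$. These primes are fixed by $\sigma$. Therefore $\sigma$ acts trivially on $\mathbf A(K'_n)$. ∎

### Choosing the primes

**Lemma 3.3.** *Let $\delta\in\Delta$ be fixed-point-free, let $N\ge1$, and let $\lambda:U\to P(\delta)/p$ be a map. There are infinitely many split primes $v$ of type $\delta$ with $\lambda_v\equiv\lambda\pmod{\mathfrak m^N}$.*

*Suppose also that $X=0$, that $S$ is a finite set of split primes, and that $b\in B_S^\delta$. Then we may require in addition that the chosen prime of $K$ above $v$ has class $b$ in $B_S$.*

*Proof.* Choose $n$ with $p^n\ge N$. By (3.1), it suffices to make $\lambda_v$ and $\lambda$ agree on $G_n$-coinvariants.

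Put $L=K_n(\mu_p)$ and $E=U_n/p$. The group $E$ embeds in $K_n^\times/p$. It therefore embeds in $L^\times/p$, since $p\nmid[L:K_n]$. The field $M=L(E^{1/p})$ is Galois over $k$, and $\operatorname{Gal}(M/L)=\operatorname{Hom}(E,\mu_p)$.

For the second assertion put $H=H_S$. Otherwise put $H=K$ and $b=0$. When $X=0$, the group $B_S$ is generated by the inertia groups above $S$, while $M/K$ is unramified outside $p$. So $H\cap M=K$ in both cases, and
$$\operatorname{Gal}(MH/L)=\operatorname{Hom}(E,\mu_p)\times\operatorname{Gal}(H/K).$$

We have $K_n\cap k(\mu_p)=k$, so $\delta$ extends to $L$ acting trivially on $\mu_p$. Lift it further to $\tilde\delta\in\operatorname{Gal}(MH/k)$ of the same order $o$. This is possible because $p\nmid o$.

The map $E\to\mathbb F_p[\mathcal G/G_n\langle\delta\rangle]$ induced by $\lambda$ is equivariant. So it is determined by its coordinate at the identity coset, which is a $\delta$-invariant functional $\tau:E\to\mathbb F_p\cong\mu_p$. The element $(\tau,b)$ commutes with $\tilde\delta$. Let $g$ be its $o$-th root in the cyclic $p$-group it generates.

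By Chebotarev's theorem, infinitely many primes $\mathfrak P$ of $MH$ have Frobenius $g\tilde\delta$ over $k$. Let $v$ be the prime of $k$ below such a $\mathfrak P$. Then $Nv\equiv1\pmod p$, and the Frobenius of $\mathfrak P$ over $K$ is $(g\tilde\delta)^o=(\tau,b)$. Thus the $p$-th power residue symbol at $\mathfrak P\cap K_n$ restricts to $\tau$ on $E$, and $\mathfrak P\cap K$ has Artin symbol $b$.

Finally, a place of $K_\infty$ above $\mathfrak P\cap K_n$ has Frobenius $\gamma\delta$ with $\gamma\in G_n$. Since $\delta-1$ is invertible on $G_n$, this element is conjugate to $\delta$ under $G_n$. So another place above the same prime of $K_n$ has Frobenius exactly $\delta$. Choose that place, and let $\chi_v$ be the power residue symbol. ∎

## 4. Two constructions

The first construction starts from trivial class groups and prescribes a presentation modulo $p$.

**Proposition 4.1.** *Let $K_\infty/k$ be a tower with $X=0$. Let $S_0$ be a finite set of split primes with $\lambda_{S_0}$ surjective, and assume $S_0=\emptyset$ in type I. Let $V\neq0$ and $W$ be projective modules such that*
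$$P_\infty\oplus V\cong W\oplus P_{S_0}\oplus Q_1\oplus Q_2 .\tag{4.1}$$
*Here each $Q_i$ is assumed to be a direct sum of modules $P(\delta)$ with $\delta$ fixed-point-free, and to have $V$ as a direct summand.*

*Then for every map $\beta:W\to V/p$ and every $N\ge1$, there are a map $\beta'\equiv\beta\pmod{\mathfrak m^N}$ and an adapted extension $k'/k$ such that*
$$A(K_n')^\varepsilon\cong(\operatorname{coker}\beta')_{G_n}\quad\text{for all }n,$$
*compatibly with norms.*

*Proof.* Write $Q_1=V\oplus D_1$ and put $D=P_{S_0}\oplus D_1\oplus Q_2$. Lift $\lambda_{S_0}$ to a surjection $U\to P_{S_0}$. By Lemma 3.1, (4.1) and cancellation, we can identify $U=W\oplus D$ so that $\lambda_{S_0}$ is the projection. Define the target map
$$\lambda=\beta\oplus\mathrm{id}:\ U\to(V\oplus D)/p=(P_{S_0}\oplus Q_1\oplus Q_2)/p .$$

In type I we make one further normalization. There $Q_1\oplus Q_2=\Lambda^t$ for some $t$, and $U/\mathfrak mU=\mathcal O_k[1/p]^\times\otimes\mathbb F_p$. The sum of the $t$ coordinates of $\lambda$ induces a functional $s:U/\mathfrak mU\to\mathbb F_p$, which is nonzero because $Q_2\ne0$. Let $\mathfrak p$ be the prime of $k$ above $p$. The functional $\operatorname{ord}_{\mathfrak p}$ is also nonzero, because $A(k)=0$. After changing the identification $U=W\oplus D$ by an element of $\mathrm{GL}_r(\mathbb Z_p)$, we may assume $s=\operatorname{ord}_{\mathfrak p}$.

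*Choice of primes.* By Lemma 3.3, choose a set $S_1$ of new split primes with $P_{S_1}=Q_1$, such that $\lambda_{S_1}$ is congruent modulo $\mathfrak m^N$ to the $Q_1$-component of $\lambda$. Then
$$B:=B_{S_0\cup S_1}\cong\operatorname{coker}(\beta\bmod\mathfrak m).$$
This is a quotient of $V$, so there is a surjection $Q_2\to B$. It sends the generator of each summand $P(\delta)$ to an element of $B^\delta$.

By Lemma 3.3 again, choose a set $S_2$ of new split primes with $P_{S_2}=Q_2$, having these classes in $B$, and such that $\lambda_{S_2}$ is congruent modulo $\mathfrak m^N$ to the $Q_2$-component of $\lambda$. Put $S=S_0\cup S_1\cup S_2$.

*The module.* Write $\lambda_S:W/p\oplus D/p\to V/p\oplus D/p$ in blocks:
$$\begin{pmatrix}\beta_{11}&\beta_{12}\\ \beta_{21}&\beta_{22}\end{pmatrix}\equiv\begin{pmatrix}\beta&0\\0&1\end{pmatrix}\pmod{\mathfrak m^N}.$$
Then $\beta_{22}$ is invertible, and $Y_S\cong\operatorname{coker}\beta'$ with $\beta'=\beta_{11}-\beta_{12}\beta_{22}^{-1}\beta_{21}$. In particular $|B_S|=|B|$, so the natural surjection $B_S\to B$ is bijective.

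*The field.* In type II use Lemma 3.2(a). In type I, consider the $\mathbb F_p$-valued character $\sum_{v\in S}\chi_v-\operatorname{ord}_{\mathfrak p}$ of
$$k_\infty^\times\times k_{\mathfrak p}^\times\times\prod_{v\nmid p\infty}\mathcal O_v^\times ,$$
where $k_\infty^\times$ is the archimedean factor. It kills $\mathcal O_k[1/p]^\times$ because $s=\operatorname{ord}_{\mathfrak p}$. Since $A(k)=0$, it extends to an idèle class character of order $p$. Each $\chi_v$ is nontrivial on $\mathcal O_v^\times$, whose image in $\kappa^\times$ has index $Nv+1$, which is prime to $p$. So the corresponding extension $k'$ is adapted to $S$.

A prime of $K'$ above $S_2$ maps in $B$ to the class of the prime of $K$ below it. These classes generate $B\cong B_S$, so Lemma 3.2(b) applies. ∎

The second construction produces a relation that lies exactly in a given ideal.

**Proposition 4.2.** *Let $K_\infty/k$ be a tower of type II. Assume that $\mathbb F$ is a field and that some $\delta\in\Delta_0$ is fixed-point-free. Suppose $X\cong\Lambda/R$, where $R\subset\mathfrak m$ is a $\Delta_0$-stable ideal with $\dim_{\mathbb F}(R/\mathfrak mR)^{\Delta_0}<r$.*

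*Let $f\in\mathfrak mR$ be invariant and let $N\geq1$. Then there are an invariant $f'\in R$ with $f'\equiv f\pmod{\mathfrak m^N}$ and an adapted extension $k'/k$ such that*
$$A(K'_n)^\varepsilon\cong\big(\Lambda/(2R+\Lambda f')\big)_{G_n}\quad\text{for all }n.$$

*Proof.* Let $H/K$ be the class field of $\mathbf A(K)/2\cong\mathbb F$. The element $\delta$ acts trivially on $\operatorname{Gal}(H/K)$. The argument of Lemma 3.3, with $n=0$ and $M=K$, gives a split prime of type $\delta$ with nonzero class in $\operatorname{Gal}(H/K)$. Let $T$ consist of this prime. Then $P_T\to X$ is onto.

The summand $\Lambda$ of $P_T$ belonging to the trivial character maps onto $X$, with kernel $R$. By projectivity it has a complement $Z$ that maps to zero. So $\operatorname{div}(U)=R\oplus Z$, and we can write
$$U=U'\oplus Z,\qquad \operatorname{div}=\pi\oplus\mathrm{id},\qquad \pi:U'\twoheadrightarrow R,\qquad U'\cong\Lambda\oplus P_\infty .$$

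Let $\mathcal N\subset K^\times/2$ be the Kummer group of $H/K$. The inverse of a faithful character is faithful, so $\mathcal N=\mathcal N^\varepsilon$, and $\mathcal N$ is a line over $\mathbb F$. Its elements have even valuation everywhere. The class group of $K$ modulo the primes above $2$ and $T$ has trivial $\varepsilon$-part. Hence $\mathcal N\subset U_0/2=U/\mathfrak mU$, and $\mathcal N$ is killed by $\operatorname{div}$ modulo $\mathfrak m$.

The kernel of $(U'/\mathfrak mU')^{\Delta_0}\to R/\mathfrak mR$ has dimension at least $(r+1)-(r-1)=2$. Choose $\bar w$ in this kernel and outside $\mathcal N$. Since $\pi(\mathfrak mU')=\mathfrak mR$, we can lift $\bar w$ to an invariant $w\in U'$ with $\pi(w)=f$. Then $U'=\Lambda w\oplus Q$ with $Q\cong P_\infty$.

By (3.2) and Lemma 3.3, there is a set $S$ of split primes with $P_S=Q$, such that $\lambda_S$ is congruent modulo $\mathfrak m^N$ to the projection $U\to Q/2$. Then $\lambda_S$ induces an automorphism of $Q/2$. So its kernel on $U'$ is $\Lambda w'+2U'$ for an invariant $w'\in w+\mathfrak m^NQ$. Put $f'=\pi(w')$. Eliminating $Z$, and then $Q/2$, gives
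$$Y_S=\operatorname{coker}(U'\to\Lambda\oplus Q/2)=\Lambda/(2R+\Lambda f').$$

Choose $k'$ by Lemma 3.2(a). Since $B_S/2\cong\mathbb F$, the map $B_S/2\to\mathbf A(K)/2$ is bijective. By Lemma 3.2(b), it remains to show that the primes of $K$ above $S$ generate $\mathbf A(K)/2$.

If they did not, some nontrivial $a\in\mathcal N$ would be a square at all of them. Then $a$ would lie in the kernel of $(\operatorname{div},\lambda_S)$ modulo $\mathfrak m$, which is the line $\mathbb F\bar w$. This would force $\mathcal N=\mathbb F\bar w$, contrary to the choice of $\bar w$. ∎

## 5. Starting towers and finite determinacy

**Lemma 5.1.** *(a) For odd $p$ and any $d$, there are towers of type I with $r$ arbitrarily large.*

*(b) Let $\Delta_0=(\mathbb Z/3)^2$ or $\mathbb Z/21$ act on $G\cong\mathbb Z_2^d$, and let $\theta_1,\dots,\theta_s\in\Delta_0$. There are towers of type II with $X=0$, with $r$ arbitrarily large, and with $|C|=3^j$ or $7\cdot3^j$ respectively, for some $j\ge 1$. They can be chosen together with a set $S_0$ of $s$ split primes, of types $\theta_1,\dots,\theta_s$, such that $\lambda_{S_0}$ is surjective.*

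*Proof.* (a) Let $E=\mathbb Q(\sqrt{-1})$ if $p\equiv3\pmod 4$, and $E=\mathbb Q(\sqrt{-p})$ if $p\equiv1\pmod4$. Then $p$ does not split in $E$. Dirichlet's formula gives $h_E\le(p-1)/2$, so $A(E)=0$.

Let $k$ be a layer of degree $r\geq d$ in the cyclotomic $\mathbb Z_p$-extension of $\mathbb Q$, and put $K=Ek$. Then $K$ has one prime above $p$, and $A(K)=0$ by [W2, Theorem 10.4]. Also $K\not\subset k(\mu_p)$, since $2$ ramifies in $E$. By class field theory, the Galois group of the compositum of all $\mathbb Z_p$-extensions of $K$ has minus part $\mathbb Z_p^r$. Take a quotient $\mathbb Z_p^d$ of it.

(b) Let $C_0$ be trivial or of order $7$, respectively. Choose an imaginary abelian field $k$ with $r\ge d+s$, and an abelian field with group $\Delta_0\times C_0$ over $\mathbb Q$. Take their conductors prime to each other and to $3$. Let $K^{(j)}$ be the $j$-th layer of the cyclotomic $\mathbb Z_3$-extension of their compositum.

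Washington [W1] proved that, for $\ell\neq p$, the $p$-part of the class number is bounded in the cyclotomic $\mathbb Z_\ell$-extension of an abelian field. So the injection $A(K^{(j-1)})\to A(K^{(j)})$ of $2$-class groups is bijective for large $j$. For large $j$ the primes above $2$ are also inert in $K^{(j)}/K^{(j-1)}$.

Fix such a $j$, and put $K=K^{(j)}$ and $C=C_0\times\mathbb Z/3^j$. The subgroup of order $3$ in $C$ acts trivially on $A(K)$ and fixes the primes above $2$. So $K/k$ is a tower of type II with $d=0$ and $\mathbf A(K)=0$.

When $d=0$, every element of $\Delta$ is fixed-point-free. Since $r\ge s$, Lemmas 3.1 and 3.3 give a set $S_0$ of primes with Frobenius elements $\theta_i$ in $K/k$, such that the residue map on $U_0$ is onto.

Let $\mathcal Z$ be the Galois group of the compositum of the $\mathbb Z_2$-extensions of $K$ in which the primes above $S_0$ split completely. By class field theory, $\mathbb Q_2\otimes\mathcal Z$ is the quotient of $\mathbb Q_2\otimes K\cong\mathbb Q_2[\Delta]^{2r}$ by the image of the global units and by $s$ cyclic submodules. Rationally, the global units embed in $\mathbb Q_2[\Delta]^r$. Hence $\mathbb Q_2\otimes\mathcal Z$ contains $\mathbb Q_2[\Delta]^{r-s}$.

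Since $\mathbb Z_2[\Delta]$ is a product of discrete valuation rings, $\mathcal Z$ surjects onto $\mathbb Z_2[\Delta]^d$, and hence onto $G$. This defines $K_\infty$. By the Schur–Zassenhaus theorem, $\operatorname{Gal}(K_\infty/k)=G\rtimes\Delta$ and the primes of $S_0$ are split of types $\theta_i$. By Nakayama's lemma, $X=0$ and $\lambda_{S_0}$ is onto. ∎

In the next two lemmas $\mathbb F$ is a field and $\mathfrak n$ is the maximal ideal of the power series ring. In characteristic $p$, every automorphism of that ring preserves the ideals $(x_1^{p^n},\dots,x_d^{p^n})$. The first lemma is classical (cf. [Sa]).

**Lemma 5.2.** *Let $f=(f_1,\dots,f_c)^{\rm t}$ have entries in $\mathfrak n\subset\mathbb F[[x_1,\dots,x_d]]$. Suppose that the $f_i$ and the $c\times c$ minors of the Jacobian matrix $Df$ generate an ideal containing $\mathfrak n^s$. If $g\equiv f\pmod{\mathfrak n^{2s+2}}$, then some $\mathbb F$-automorphism of the ring carries the ideal $(g)$ to $(f)$.*

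*Proof.* Suppose $g\equiv f\pmod{\mathfrak n^N}$ with $N\ge2s+2$. By Cramer's rule, $g-f=Df\cdot\xi+Mf$, where the vector $\xi$ and the matrix $M$ have entries in $\mathfrak n^{N-s}$. Expanding gives
$$(1-M)\,g(x-\xi)\equiv f\pmod{\mathfrak n^{N+1}}.$$
Iterate. The composed substitutions and matrices converge, because $N-s\to\infty$. ∎

**Lemma 5.3.** *Let $\operatorname{char}\mathbb F=2$ and let $f$ be (1.3). Grade the power series ring by $\mathbb Z/3$, giving $x,y',u$ weight $1$, giving $y,x',v$ weight $2$, and giving $z,z'$ weight $0$. Let $I=(x,y,x',y',u,v)$. If $g\in I$ has weight $0$ and $g\equiv f\pmod{\mathfrak n^5}$, then some $\mathbb F$-automorphism carries $g$ to $f$.*

*Proof.* The Jacobian ideal $J$ of $f$ is generated by $u$, $v$, the three forms $x^2+yz$, $y^2+xz$, $xy$, and their primed copies. Multiplying $x^2+yz$ and $y^2+xz$ by $x$, $y$ and $z$ shows that
$$x^3,\ y^3,\ x^2z,\ y^2z,\ xz^2,\ yz^2\in J.$$
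So $J$ contains $(x,y)(x,y,z)^2$, and likewise for the primed variables.

We claim that every monomial in $I$ of weight $0$ and degree at least $5$ lies in $J$. We may assume it is $ab$, with $a$ a monomial in $x,y,z$ and $b$ a monomial in $x',y',z'$.

- If $a,b\in I$, one of them has degree at least $3$, and so lies in $J$.
- Otherwise, by symmetry, $b$ is a power of $z'$. Then $a\in(x,y)$ has weight $0$, so it is divisible by $xy$, $x^3$ or $y^3$.

This proves the claim.

Now suppose $g\equiv f\pmod{\mathfrak n^N}$ with $N\ge5$. By the claim, $g-f=\sum_t\xi_t\,\partial f/\partial t$, where $t$ runs over the variables and $\xi_t\in\mathfrak n^{N-2}$. We may take each $\xi_t$ of the same weight as $t$.

The substitution $t\mapsto t-\xi_t$ preserves the grading. It therefore preserves $I$, which is the ideal generated by all elements of nonzero weight. It carries $g$ to a series congruent to $f$ modulo $\mathfrak n^{2N-4}\subset\mathfrak n^{N+1}$. Iterate and pass to the limit. ∎

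## 6. Proofs of Theorems A, B and C

### Proof of Theorem B

Take a tower of type I with $r>c$. Use the coordinates $x_i=\gamma_i-\gamma_i^{-1}$, where $\gamma_1,\dots,\gamma_d$ is a basis of $G$. Then $\iota x_i=-x_i$. So the $f_i$ are invariant, and they define a map $\beta:\Lambda^c\to\Omega$.

Condition (4.1) holds with $V=Q_1=\Lambda$, $W=\Lambda^c$ and $Q_2=\Lambda^{r-c}$. Apply Proposition 4.1 with $N$ large. By Lemma 5.2 and (3.1), the extension $K'_\infty/K'$ has the required class groups. ∎

### Proof of Theorem A

Let $m\ge2$ be prime to $p$, and put $f_i=x_i^m-x_1^m$ for $2\le i\le d$. Over any field of characteristic $p$, the quotient $\mathcal R$ of the power series ring by the $f_i$ is free of rank $m^d$ over the power series ring in $t=x_1^m$.

The maximal Jacobian minors are $\pm m^{d-1}\prod_{j\ne i}x_j^{m-1}$. In $\mathcal R$, their $m$-th powers are units times powers of $t$. So the Jacobian hypothesis of Theorem B and Lemma 5.2 holds.

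Write $p^n=bm+\rho_n$. In $\mathcal R$ we have $(x_1^{p^n},\dots,x_d^{p^n})=t^b(x_1^{\rho_n},\dots,x_d^{\rho_n})$. The element $t$ is a nonzerodivisor and $\rho_n<m$. So this ideal has colength
$$bm^d+\rho_n^d=m^{d-1}(p^n-\rho_n)+\rho_n^d.\tag{6.1}$$
For $p$ odd and $m$ even, Theorem B now gives the stated formula.

If $m>p+1$, then (6.1) is not eventually a polynomial in $p^n$ and $n$. Indeed, a bounded polynomial in $p^n$ and $n$ is constant, so $\rho_n^d-m^{d-1}\rho_n$ would be eventually constant. But $\rho_n$ takes each of the values $1$ and $p$ infinitely often. This would give
$$m^{d-1}=1+p+\dots+p^{d-1}\le(p+1)^{d-1},$$
which is false. Taking $m=2p+2$ settles odd $p$.

Now let $p=2$, and write $d=2a+3b$ with $a,b\geq0$. Let $G=\mathbb Z_2[\zeta_3]^a\oplus\mathbb Z_2[\zeta_7]^b$, where the two rings are taken inside $\overline{\mathbb Q}_2$ and have ranks $2$ and $3$. Let a generator $\delta$ of $\Delta_0=\mathbb Z/21$ act on the summands by $\zeta_3$ and $\zeta_7$. It is fixed-point-free, and $P(\delta)=\Lambda$.

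Take a tower from Lemma 5.1(b) with $S_0=\emptyset$ and $r\ge d$. With $m=21$, the $f_i$ are invariant. By (3.2), condition (4.1) holds with $V=Q_1=\Lambda$ and $W=\Lambda^{d-1}$. Apply Proposition 4.1, and then Lemma 5.2 in each field factor of $\mathbb F$. This shows that $\log_2|A(K'_n)^\varepsilon|$ is $\dim_{\mathbb F_2}\mathbb F$ times (6.1).

By (2.1), this function is an integer linear combination of the functions $e_n$ of the $\mathbb Z_2^d$-extensions $(K'_\infty)^{C'}/(K')^{C'}$. So at least one of these is not eventually a polynomial in $2^n$ and $n$. ∎

### Proof of Theorem C

Let $G=\mathbb Z_2[\zeta]^4\cong\mathbb Z_2^8$, where $\zeta=\zeta_3$. Let $\Delta_0=\langle\delta,\theta\rangle\cong(\mathbb Z/3)^2$ act by
$$\delta=\operatorname{diag}(\zeta,\zeta,\zeta,\zeta),\qquad\theta=\operatorname{diag}(\zeta,\zeta^2,1,\zeta).$$
Then $\delta$ is fixed-point-free. Take a tower from Lemma 5.1(b) with $r\ge10$, and with $S_0$ consisting of two primes of type $\theta$. Here $|C|=3^j$. Since $2$ is a primitive root modulo $3^j$, the ring $\mathbb F$ is a field.

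Fix $\omega\in C$ of order $3$. Say that an element has weight $(a,b)$ if $\delta$ and $\theta$ act on it by $\omega^a$ and $\omega^b$. Name the eight coordinates of $\Lambda$ as follows.

| $x$ | $x'$ | $y$ | $y'$ | $z$ | $z'$ | $u$ | $v$ |
|---|---|---|---|---|---|---|---|
| $(1,1)$ | $(2,2)$ | $(1,2)$ | $(2,1)$ | $(1,0)$ | $(2,0)$ | $(1,1)$ | $(2,2)$ |

The polynomial $f$ of (1.3) is invariant, and the $\theta$-weights are those of Lemma 5.3. Let $I=(x,y,x',y',u,v)\subset\Omega$, and let $R\subset\Lambda$ be its preimage.

*First extension.* Take $V=\Lambda$ and
$$W=\Lambda(0,1)\oplus\Lambda(0,2)\oplus\bigoplus_{a,b\in\{1,2\}}\Lambda(a,b)^2 .$$
By (3.2), $P(\delta)=\bigoplus_b\Lambda(0,b)$ and $P(\theta)=\bigoplus_a\Lambda(a,0)$. Comparing weights gives
$$P(1)^r\oplus\Lambda\cong W\oplus P(\theta)^2\oplus P(\delta)\oplus P(1)^{r-2}.$$
So (4.1) holds with $Q_1=P(\delta)$ and $Q_2=P(1)^{r-2}$.

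Let $\beta:W\to\Omega$ send six generators of the appropriate weights to $x,y,x',y',u,v$, and the other four to $0$. Apply Proposition 4.1 with $N=2$.

Every generator of $W$ has nonzero $\theta$-weight, so $\operatorname{im}\beta'\subset I$. An element of $\mathfrak m^2\Omega$ of nonzero $\theta$-weight lies in $\mathfrak mI$. So $\operatorname{im}\beta'=I$ by Nakayama's lemma. We obtain a tower $K'_\infty/k'$ of type II whose module $X$ is exactly $\Lambda/R$.

*Second extension.* The invariant part of $R/\mathfrak mR$ is spanned by $2$, and $f\in R^2\subset\mathfrak mR$. Apply Proposition 4.2 to $K'_\infty/k'$ with $N=5$. We obtain a tower $K''_\infty/k''$ with
$$A(K''_n)^\varepsilon\cong Y_{G_n},\qquad Y=\Lambda/(2R+\Lambda f').$$
The reduction of $f'$ modulo $2$ satisfies the hypotheses of Lemma 5.3. Hence $\dim_{\mathbb F}Y_{G_n}/2=\mathrm{HK}(2^n)$. The module $2Y_{G_n}$ is a quotient of $(\Lambda/R)_{G_n}$, which has dimension $4^n$.

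Let $C_3\le C$ be the subgroup of order $3$. Let $e_n$ and $\tilde e_n$ belong to the $\mathbb Z_2^8$-extensions $K''_\infty/K''$ and $(K''_\infty)^{C_3}/(K'')^{C_3}$. By (2.1),
$$e_n-\tilde e_n=[\mathbb F:\mathbb F_2]\,\mathrm{HK}(2^n)+O(4^n).$$
Compare this with (1.1). The two extensions have the same $m_0$ and $l_0$, and their invariants $\alpha^*$ differ by $[\mathbb F:\mathbb F_2]\,e_{\rm HK}(f)$. ∎

## 7. Proof of Theorem D

Of the preceding results, this section uses only Lemma 2.1. The use of Kida's formula to compute $\mathbb Z_p[[H]]$-ranks follows Hachimori–Sharifi [HS]. Step 4 was suggested by Kato's congruences [Ka].

**Step 1: the extension.** Let $\mathbb L$ be the maximal pro-$3$ extension of $\mathbb Q$ unramified outside $\{3,7\}$. Let $\mathbb Q_\infty=\bigcup\mathbb Q_a$ be the cyclotomic $\mathbb Z_3$-extension, and put $\mathcal H=\operatorname{Gal}(\mathbb L/\mathbb Q_\infty)$.

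The field $\mathbb Q_\infty$ is the maximal pro-$3$ extension of $\mathbb Q$ unramified outside $3$, and $7$ is inert in it. So $\mathcal H^{\rm ab}$, and hence $\mathcal H$, is generated by one tame inertia group at $7$.

Leopoldt's conjecture holds for the abelian field $\mathbb Q_a$ (Brumer). By class field theory, the maximal abelian extension of $\mathbb Q_a$ inside $\mathbb L$ therefore has ramification index $3^{a+1}$ at $7$. Thus $\mathcal H$ is infinite, and $\mathcal H\cong\mathbb Z_3(1)$.

Put $F^+=\mathbb Q(\cos\frac{2\pi}7)$. The prime $3$ is inert in $F^+$ and ramified in $\mathbb Q_1$. So its decomposition group surjects onto the Frattini quotient $\operatorname{Gal}(F^+\mathbb Q_1/\mathbb Q)$, and hence equals $\operatorname{Gal}(\mathbb L/\mathbb Q)$. Its inertia field is then abelian over $\mathbb Q$ and unramified outside $7$, so it equals $F^+$.

In $E=\mathbb Q(\sqrt{-31})$, the prime $3$ is inert and $7$ splits. So $F=EF^+$ has one prime above $3$, and it is totally ramified in $F_\infty=E\mathbb L$. Choose $\Gamma=\overline{\langle\gamma\rangle}\subset\operatorname{Gal}(F_\infty/F)$ lifting $\operatorname{Gal}(\mathbb Q_\infty/\mathbb Q)$. Then
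$$\operatorname{Gal}(F_\infty/E)=\mathcal H\rtimes\Gamma,\qquad \operatorname{Gal}(F_\infty/F)=H\rtimes\Gamma,\qquad H=\mathcal H^3 ,$$
and the ramification hypotheses of (1.2) hold. Let $L_{m,a}$ be the fixed field of $\mathcal H^{3^m}\Gamma^{3^a}$. The $n$-th layer of $F_\infty/F$ is $L_{n+1,n}$.

A number field between $F^+$ and $\mathbb L$ has trivial $3$-class group. Indeed its Hilbert $3$-class field lies in $\mathbb L$, and $\mathbb L/F^+$ is totally ramified at $3$. So $A(L_{m,a})=A(L_{m,a})^-$ for $m\ge1$.

Apply Lemma 2.1 with $C=\operatorname{Gal}(E/\mathbb Q)$ and pass to the limit. The ramification at $7$ is infinite, so we get an exact sequence
$$0\to\Big(\mathbb Z_3\otimes\prod_{w\mid7}\kappa(w)^\times\Big)^-\to\mathcal X_{\mathcal H^{3^m}\Gamma^{3^a}}\to A(L_{m,a})^-\to0,\tag{7.1}$$
where the $\kappa(w)$ are residue fields of $L_{m,a}$. Injectivity holds because $(\mathbb Z_3\otimes\mathcal O_{L_{m,a}}[1/3]^\times)^-=0$. There are two primes $w\mid 7$, each of degree $3^a$, and they are complex conjugate. So the first term is cyclic of order $3^{a+1}$.

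**Step 2: two Bernoulli numbers.** Let $\chi=\left(\frac{\cdot}{31}\right)$ and $s(x)=\sum_{0<b\le x}\chi(b)$. The values $s(1),\dots,s(15)$ are
$$1,2,1,2,3,2,3,4,5,6,5,4,3,4,3 .$$
In particular $h_E=3$.

Let $\psi$ be the cubic character of conductor $q\in\{7,9\}$ with $\psi(2)=\zeta_3$. In $B_{1,\chi\psi}=\sum_{a\bmod 31q}\chi\psi(a)\{a/31q\}$, substitute $a=31c-qb$. This shows that $\frac12B_{1,\chi\psi}$ is a root of unity times $\sum_{0<c<q/2}\psi(c)\,s(31c/q)$. That sum equals
$$2+4\zeta_3+3\zeta_3^2=\zeta_3-1\quad(q=7),\qquad 1+2\zeta_3+3\zeta_3^2=\zeta_3^2-1\quad(q=9).$$
Both are uniformizers of $\mathbb Z_3[\zeta_3]$.

By the analytic class number formula, the first value gives $|A(F)|=9$. The second shows that Iwasawa's power series for $E$ has $\mu=0$ and $\lambda=1$. Hence $|A(L_{0,a})^-|=3^{a+1}$. The minus Iwasawa module has no nonzero finite submodule [W2, Proposition 13.28], so $\varprojlim_aA(L_{0,a})^-\cong\mathbb Z_3$.

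**Step 3: the rank.** The limit of (7.1) over $a$, with $m=0$, gives $\mathcal X_{\mathcal H}\cong\mathbb Z_3^2$. So $\mathcal X$ has two generators over $\mathbb Z_3[[\mathcal H]]$.

Kida's formula [Ki] concerns a Galois $p$-extension $L'/L$ of CM fields with $\mu^-(L)=0$. When $\mu_p\not\subset L$, it reads
$$\lambda^-(L')=[L'_\infty:L_\infty]\,\lambda^-(L)+\sum_w(e_w-1).$$
Here $L_\infty,L'_\infty$ are the cyclotomic $\mathbb Z_p$-extensions, $w$ runs over the primes of $(L'_\infty)^+$ prime to $p$ that split in $L'_\infty$, and $e_w$ is the ramification index over $L_\infty^+$.

In our case it gives $\lambda^-(L_{m,a})=3^m+(3^m-1)$ for $a\geq m$. By (7.1), $\mathcal X_{\mathcal H^{3^m}}$ then has $\mathbb Z_3$-rank $2\cdot3^m$ for every $m$. So $\mathcal X$ is free of rank $2$ over $\mathbb Z_3[[\mathcal H]]$, and free of rank $6$ over $\mathbb Z_3[[H]]$.

**Step 4: Eisenstein polynomials.** Let $\tau$ generate $\mathcal H$, and let $\Phi_{3^j}$ be the cyclotomic polynomial. For $j\geq0$ put
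$$\mathcal X_j=\mathcal X/\Phi_{3^j}(\tau)\mathcal X,\qquad D_j(a)=v_3\det\nolimits_{\mathbb Z_3}(\gamma^{3^a}-1\mid\mathcal X_j).$$
The lattice $\mathcal X_{\mathcal H^{3^m}}$ is rationally the direct sum of $\mathcal X_0,\dots,\mathcal X_m$. So (7.1) gives
$$\log_3|A(L_{m,a})^-|+a+1=\sum_{j=0}^mD_j(a).\tag{7.2}$$
By Step 2, $D_0(a)=2a+2$ and $D_1(0)=1$.

We claim that $D_j(0)=1$ for all $j\ge1$. Put $t=\tau-1$ and $M=\mathcal X/3$, so that $\mathcal X_j/3=M/t^{2\cdot3^{j-1}}M$. The group $M/(t^2M+(\gamma-1)M)$ has order $3$, and its quotient $M/(tM+(\gamma-1)M)$ is nonzero. Hence
$$tM\subset t^2M+(\gamma-1)M.$$
The element $\gamma$ acts on $\mathcal H$ through $1+3\mathbb Z_3$. So $\gamma t^i\gamma^{-1}\equiv t^i$ modulo $(3,t^{i+2})$. Multiplying the last inclusion by $t^i$ therefore gives
$$t^{i+1}M\subset t^{i+2}M+(\gamma-1)M\qquad\text{for all }i\ge0.$$
It follows that $(\mathcal X_j)_\Gamma/3$ has order $3$.

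On $\mathcal X_j$, the element $\tau^{3^{j-1}}$ commutes with $\gamma$ and satisfies $\Phi_3$. So $(\mathcal X_j)_\Gamma$ is a $\mathbb Z_3[\zeta_3]$-module. A finitely generated $\mathbb Z_3[\zeta_3]$-module whose reduction modulo $3$ has order $3$ itself has order $3$. This proves the claim.

The operator $\gamma-1$ is nilpotent on $\mathcal X_j/3$. By the claim, its characteristic polynomial on $\mathcal X_j$ is Eisenstein, of degree $4\cdot3^{j-1}$. So every eigenvalue $\xi$ of $\gamma$ on $\mathcal X_j$ has $v_3(\xi-1)=1/(4\cdot3^{j-1})$. Repeated cubing gives
$$v_3(\xi^{3^{j-1}}-1)=\tfrac14,\qquad v_3(\xi^{3^n}-1)=n-j+\tfrac34\quad(n\ge j).$$
Thus $D_{n+1}(n)=3^n$, and $D_j(n)=3^{j-1}(4(n-j)+3)$ for $1\le j\le n$. By (7.2),
$$e_n=(2n+2)+\sum_{j=1}^n3^{j-1}\big(4(n-j)+3\big)+3^n-(n+1)=\frac{7\cdot3^n-3}2-n .\qquad∎$$

**Remark.** The proof of (1.2) in [LL] uses the assertion that the characteristic polynomial of $\gamma$ on $\mathcal X_{H^{p^m}}$ factors into polynomials of degree bounded independently of $m$. Step 4 exhibits irreducible factors of unbounded degree, so that step fails. Our extension is not a false Tate extension, so Theorem D does not decide the particular case considered in [Ve].
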